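\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cZ{\mathcal{Z}}
\def\wSL{\widetilde{\mathrm{SL}}(2,\RR)}
\def\vol{\operatorname{vol}}
\def\loc{\mathrm{loc}}
\def\del{\partial}
\def\vp{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\title[Anosov flows with a Lipschitz strong foliation]
{Three-dimensional Anosov flows with a Lipschitz strong stable foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anosov flows, strong stable foliation, contact flows, rigidity}
\subjclass{37D20, 37C15, 57R30}

\begin{document}

\begin{abstract}
We classify the smooth Anosov flows on closed three-manifolds whose strong
stable foliation is Lipschitz. Such a flow is a constant roof suspension, a
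contact flow, or a member of an explicit family of flows tangent to an algebraic
foliation. Neither transitivity nor an invariant volume is assumed. This answers
a question of Gogolev, Leguil and Rodriguez Hertz.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Regularity of the strong foliations}
Throughout, \emph{smooth} means $C^\infty$, $M$ is a closed connected
three-manifold, and $\vp=\{\vp^t\}$ is a smooth Anosov flow on $M$ with generator
$X$ and invariant splitting $TM=E^s\oplus\RR X\oplus E^u$. We put
$E^{cs}=E^s\oplus\RR X$ and $E^{cu}=E^u\oplus\RR X$, and write $W^s$, $W^u$,
$W^{cs}$, $W^{cu}$ for the corresponding foliations. The \emph{canonical form}
$\alpha$ is the continuous invariant one-form with
\[
 \alpha(X)=1,\qquad \ker\alpha=E^s\oplus E^u .
\]
The flow is \emph{conservative} if it preserves a smooth volume, and
\emph{dissipative} otherwise.

The weak bundles $E^{cs}$ and $E^{cu}$ are always of class $C^1$ \cite{Ha}, while
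the strong bundles are usually only H\"older continuous. There are two classical
exceptions. If $\vp$ is a \emph{constant roof suspension} of an Anosov
diffeomorphism of the torus, then $\alpha$ is a smooth closed form. If $\vp$ is a
\emph{contact flow}, then $\alpha$ is a smooth contact form. In both cases
$E^s=E^{cs}\cap\ker\alpha$ is of class $C^1$. Following work of Plante \cite{Pl},
Foulon and Hasselblatt proved a converse for conservative flows.

\begin{theo}[\cite{FH}]
If $\vp$ is conservative and $E^s\oplus E^u$ is Lipschitz, then $\vp$ is a
constant roof suspension or a contact flow.
\end{theo}

For dissipative flows it can happen that just one of the two strong bundles is
regular. Such flows are an exceptional case in the rigidity theorem of Gogolev,
Leguil and Rodriguez Hertz \cite{GLR}. They showed that a conjugacy between
smooth transitive flows is smooth, unless it exchanges the two SRB measures or
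one of the strong foliations is $C^1$. They also showed that the latter property
fails on an open dense set of flows, and asked for a classification of the flows
with a $C^1$ strong stable foliation \cite[Section 2, Further questions]{GLR}. Gu
and Shi \cite{GS} then studied the question for transitive flows of class
$C^{1+\text{H\"older}}$. They classified the flows with one $C^1$ strong foliation
inside the conjugacy class of a given such flow, where one of the Jacobians can
be varied. This leaves open which smooth flows have the property.

We answer the question under a weaker hypothesis. Denote by $W^s_\delta(z)$ the
$\delta$-neighborhood of $z$ in its strong stable leaf. For $0<\kappa\le1$, we
call $W^s$ \emph{$\kappa$-H\"older} if for every small $\delta>0$ there is $C>0$
such that
\begin{equation}\label{eq:holder}
 d\big(w,W^s_{2\delta}(z')\big)\le C\,d(z,z')^\kappa
 \qquad\text{when } d(z,z')<\delta \text{ and } w\in W^s_\delta(z).
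\end{equation}
For $\kappa=1$ we call $W^s$ \emph{Lipschitz}. This holds if $E^s$ is Lipschitz,
if $W^s$ has $C^1$ foliation charts, or if its local holonomies are uniformly
Lipschitz.

\begin{theo}\label{thm:main}
Let $\vp$ be a smooth Anosov flow on a closed connected three-manifold. If $W^s$
is Lipschitz, then $\vp$ is transitive and at least one of the following holds.
\begin{enumerate}
\item $\vp$ is a constant roof suspension.
\item $\vp$ is a contact flow.
\item $E^s$ is smooth.
\end{enumerate}
Conversely, $E^s$ is of class $C^1$ in each of these cases.
\end{theo}

The flows of the third kind are listed in Theorem \ref{thm:smooth} below. For
transitive dissipative flows, the threshold lies strictly below the Lipschitz
class.

\begin{theo}\label{thm:holder}
Suppose that $\vp$ is transitive and has a periodic orbit whose multipliers
$|\mu|<1<|\lambda|$ satisfy $|\mu||\lambda|^\kappa>1$ for some $0<\kappa\le1$. If
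$W^s$ or $E^s$ is $\kappa$-H\"older, then $\vp$ is a constant roof suspension or
$E^s$ is smooth.
\end{theo}

Every transitive dissipative flow has such an orbit for some $\kappa<1$; see
Subsection \ref{sec:prelim}.

\subsection{Flows with a smooth strong stable bundle}
Let $G$ be either $\wSL$ or the solvable group $\mathrm{Sol}$, and let $\Gamma$ be
a cocompact lattice in $G$. The algebraic Anosov flow on $\Gamma\backslash G$ has
a generator $X_0$ and a canonical form $\alpha_0$, both induced from left
invariant objects on $G$. We denote its weak stable foliation by $\cF_\Gamma$,
and normalize $X_0$ so that $\cF_\Gamma$ is defined by a left invariant form
$\eta_0$ with
\[
 d\eta_0=\alpha_0\wedge\eta_0 .
\]
The form $\alpha_0$ is contact for $G=\wSL$ and closed for $G=\mathrm{Sol}$. We
use the following consequence of work of Ghys \cite{Gh2} and Barbot \cite{Ba1},
in the form given by Asaoka.

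\begin{theo}[{\cite[Theorem 1.5]{As1}}]\label{thm:algebraic}
Suppose that $E^s$ and $E^u$ are orientable and $E^{cs}$ is smooth. Then a smooth
diffeomorphism from $M$ to some $\Gamma\backslash G$ sends $W^{cs}$ to
$\cF_\Gamma$.
\end{theo}

The next theorem completes the classification. Its orientability assumption is
satisfied on a cover of degree at most four.

\begin{theo}\label{thm:smooth}
Suppose that $E^s$ and $E^u$ are orientable, $E^s$ is smooth, and $\vp$ is not a
constant roof suspension. Then, up to a smooth diffeomorphism,
$M=\Gamma\backslash\wSL$, $W^{cs}=\cF_\Gamma$, and
\begin{equation}\label{eq:normal}
 (\alpha_0+\theta)(X)=h
\end{equation}
for a smooth closed one-form $\theta$ and a constant $h>0$.

Conversely, if a smooth Anosov flow has weak stable foliation $\cF_\Gamma$ and
satisfies \eqref{eq:normal}, then $E^s=T\cF_\Gamma\cap\ker(\alpha_0+\theta)$, which
is smooth.
\end{theo}

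Thus one obtains all these flows by taking an Anosov vector field with weak
stable foliation $\cF_\Gamma$ and rescaling it to satisfy \eqref{eq:normal}. Any
vector field tangent to $\cF_\Gamma$ and $C^1$-close to $X_0$ can be used. The
family contains time changes of the quasi-Fuchsian flows of Ghys \cite{Gh1}, and
the dissipative flows coming from Asaoka's non-homogeneous actions of the affine
group \cite{As2}.

Contact Anosov flows are $\RR$-covered \cite{Ba2}, and so are the foliations
$\cF_\Gamma$. Hence Theorems \ref{thm:main} and \ref{thm:smooth} give the
following.

\begin{coro}
An Anosov flow with a Lipschitz strong stable foliation is $\RR$-covered. If no
finite cover of $M$ is a Seifert manifold or a torus bundle, for instance if $M$
is hyperbolic, then $W^s$ is Lipschitz if and only if $\vp$ is a contact flow.
\end{coro}

Theorem \ref{thm:main} is proved in Sections \ref{sec:sweep} and
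\ref{sec:dissipative}. In Section \ref{sec:sweep} we bound the integral of
$\alpha$ around a small rectangle by a volume. This gives transitivity and
settles the conservative case. In Section \ref{sec:dissipative} we use one
volume expanding periodic orbit to show that $\alpha$ is smooth along unstable
leaves. We then compare $\alpha$ on unstable leaves which converge to a volume
contracting periodic orbit. Unless $\alpha$ is smooth, the rescaled differences
converge, with all derivatives, to a form whose kernel is $E^{cs}$. This is the
main step. Theorem \ref{thm:smooth} is proved in Section \ref{sec:smooth}.

\section{Transitivity and the conservative case}\label{sec:sweep}

The hypotheses of Theorems \ref{thm:main} and \ref{thm:holder} lift to connected
finite covers. Transitivity and the smoothness of $\alpha$ or $E^s$ descend from
them. So, except in Lemma \ref{lem:alpha}, we assume from now on that $E^s$ and
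$E^u$ are oriented. We fix a smooth Riemannian metric, with volume $\vol$.

This section proves two propositions.

\begin{prop}\label{prop:transitive}
If $W^s$ is Lipschitz, then $\vp$ is transitive.
\end{prop}

\begin{prop}\label{prop:conservative}
If $W^s$ is Lipschitz and $\vp$ is conservative, then $\alpha$ is smooth.
\end{prop}

We collect standard facts in Subsection \ref{sec:prelim}, and prove the basic
estimate in Subsection \ref{sec:estimate}. The two propositions follow in
Subsections \ref{sec:transitive} and \ref{sec:conservative}.

\subsection{Preliminaries}\label{sec:prelim}
A general reference for this subsection is \cite{FiH}. The leaves of the four
invariant foliations are smooth and depend continuously on the point in the
$C^\infty$ topology. On each weak leaf, $\alpha$ restricts to a smooth closed
form.

Let $W$ be one of these foliations. A continuous section of a smooth bundle over
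$M$ is \emph{$W$-smooth} if it is smooth on each leaf and all its leafwise
derivatives are continuous on $M$. For example, $E^u$ is $W^u$-smooth, and $E^s$
and $E^{cs}$ are $W^{cs}$-smooth. A flow invariant $W^s$-smooth section is
$W^{cs}$-smooth. By Journ\'e's lemma \cite{Jo}, a section which is both
$W^u$-smooth and $W^{cs}$-smooth is smooth.

Now let $\vp$ be transitive. Then every weak leaf is dense. There are invariant
probability measures $m^+$ and $m^-$, the SRB measures, such that Lebesgue almost
every forward orbit is distributed according to $m^+$, and almost every backward
orbit according to $m^-$ \cite{BR}. They coincide if and only if $\vp$ is
conservative \cite{LS}. If they differ, the entropy formula and the uniqueness of
equilibrium states give
\[
 \int\operatorname{div}X\,dm^+<0<\int\operatorname{div}X\,dm^- .
\]
Periodic measures are dense among invariant measures. Hence a transitive
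dissipative flow has a periodic orbit with $|\lambda\mu|>1$ and another with
$|\lambda\mu|<1$, where $\lambda$ and $\mu$ are the multipliers.

The following lemma is well known; compare \cite{Pl}.

\begin{lemm}\label{lem:alpha}
If $\vp$ is transitive and $\alpha$ is smooth, then $\vp$ is a constant roof
suspension or a contact flow.
\end{lemm}

\begin{proof}
The density $|\alpha\wedge d\alpha|$ is invariant. If it is not identically zero,
then its normalization equals both $m^+$ and $m^-$. So $\vp$ is conservative. By
transitivity $|\alpha\wedge d\alpha|$ is a constant multiple of the invariant
volume, and $\alpha$ is contact.

Otherwise $d\alpha=0$, because $\iota_Xd\alpha=0$. Approximating $\alpha$ by a
closed form with rational periods, we obtain a global cross section. It is a
torus, and the return map is hyperbolic on homology. Therefore $b_1(M)=1$, and
the periods of $\alpha$ form a discrete group. So $\alpha$ defines a fibration
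over a circle whose fibers are permuted by the flow.
\end{proof}

\subsection{The integral of the canonical form around a rectangle}
\label{sec:estimate}
A \emph{transversal} is a compact embedded smooth surface $\Sigma$ transverse to
$X$. The weak foliations cut out two transverse $C^1$ foliations $\cF^s$ and
$\cF^u$ on $\Sigma$. A \emph{rectangle} is a coordinate rectangle in a $C^1$ chart
which straightens both of them. For a rectangle $Q$, put
\[
 Q_\epsilon=\bigcup_{|r|\le\epsilon}\vp^r(Q).
\]

Bounding a sum of widths by the volume of a long thin box is the device used for
distortion estimates by Ghys \cite{Gh2} and Asaoka \cite[Section 3.4]{As1}. We
apply it to $\alpha$.

\begin{lemm}\label{lem:sweep}
Suppose that $W^s$ is Lipschitz. Let $\Sigma$ be a transversal and let
$\epsilon>0$ be small. There is $C>0$ such that every sufficiently small
rectangle $Q\subset\Sigma$ satisfies
\[
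 \Big|\int_{\del Q}\alpha\Big|\le
 C\liminf_{t\to\infty}\vol\big(\vp^{-t}(Q_\epsilon)\big).
\]
\end{lemm}

\begin{proof}
Slide one stable side of $Q$ along the orbits to a strong stable arc $I$. For
$w\in I$, let $J_w$ be the short strong unstable arc from $w$ to the weak stable
plaque of the opposite side, and let $\sigma(w)$ be its endpoint. The surface
$Q'=\bigcup_{w\in I}J_w$ projects bijectively onto $Q$ along the orbits. If $Q$ is
small, the box $P=\bigcup_{|r|\le\epsilon/2}\vp^r(Q')$ is embedded and contained in
$Q_\epsilon$. The form $\alpha$ is closed on weak leaves and vanishes on strong
leaves. Hence
\[
 \int_{\del Q}\alpha=\pm\int_{\sigma(I)}\alpha .
\]
The right side is the integral of a closed form along a path in a weak stable
leaf. It does not change when we apply $\vp^{-t}$.

Fix a small $\delta$, and let $t$ be large. We keep the notation $J_w$ and
$\sigma(w)$ for the images under $\vp^{-t}$. Cut $\vp^{-t}(I)$ into arcs
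$I_j=[z_j,z_{j+1}]$ of length between $\delta/2$ and $\delta$. Let $\ell_j$ be the
length of $J_{z_j}$, so that $\max_j\ell_j\to0$ as $t\to\infty$. Since $W^{cs}$ is
$C^1$, the length of $J_w$ is comparable to $\ell_j$ for all $w\in I_j$.

By \eqref{eq:holder}, the point $z_{j+1}$ is within $C\ell_j$ of
$W^s_{2\delta}(\sigma(z_j))$. So is $\sigma(z_{j+1})$, with a larger constant. The
path $\sigma(I_j)$ lies in the weak stable plaque of $\sigma(z_j)$, and on this
plaque $\alpha$ has a uniformly Lipschitz primitive which vanishes on
$W^s_{2\delta}(\sigma(z_j))$. Thus $|\int_{\sigma(I_j)}\alpha|\le C\ell_j$, and
\[
 \Big|\int_{\del Q}\alpha\Big|\le C\sum_j\ell_j .
\]

The box $\vp^{-t}(P)$ is the union of the pieces
\[
 P_j=\bigcup_{|r|\le\epsilon/2}\ \bigcup_{w\in I_j}\vp^r(J_w),
\]
which have disjoint interiors. Each $P_j$ lies between two weak stable plaques
whose distance is comparable to $\ell_j$. Its remaining boundary consists of
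unstable arcs of length $O(\ell_j)$. For large $t$, it therefore contains the
whole slab between the two plaques over the central part of
$\bigcup_{|r|\le\epsilon/2}\vp^r(I_j)$. So $\vol(P_j)\ge c\,\ell_j$, where $c>0$
does not depend on $Q$, $t$ or $j$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Transitivity}\label{sec:transitive}
We prove Proposition \ref{prop:transitive}. Suppose that $W^s$ is Lipschitz and
$\vp$ is not transitive. Then there is a repelling basic set $R\ne M$. It has a
compact neighborhood $N$, with smooth boundary transverse to $X$, such that
$\vp^{-t}(N)\subset N$ for $t\ge0$ and $\bigcap_{t\ge0}\vp^{-t}(N)=R$. Since $M$ is
connected, $R$ is not an attractor, and so $\vol(R)=0$ by \cite{BR}.

Let $T$ be a component of $\del N$. It is a torus, with two transverse oriented
foliations $\cF^s$ and $\cF^u$. The foliation $\cF^u$ is the trace of the unstable
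set of $R$. By \cite[Section 3]{BBY}, it has finitely many closed leaves, and
every half-leaf of a non-closed leaf spirals onto one of them. In particular it
has a closed leaf.

\begin{lemm}\label{lem:class}
There is a class $a\in H^1(T;\RR)$ with the following property. Every closed leaf
$c$ of $\cF^u$ or $\cF^s$ has $a(c)\ne0$. If $c$ is oriented so that $a(c)>0$, then
its holonomy is a contraction for a leaf of $\cF^u$, and an expansion for a leaf
of $\cF^s$.
\end{lemm}

\begin{proof}
For a rectangle $Q\subset T$ we have $Q_\epsilon\subset\vp^\epsilon(N)$. Hence
$\vol(\vp^{-t}(Q_\epsilon))$ tends to $\vol(R)=0$. By Lemma \ref{lem:sweep}, the
integral of $\alpha$ around every small rectangle vanishes. So $\alpha|_T$ has
local primitives, and defines a class $a$.

A closed leaf $c$ of $\cF^u$ is a simple closed curve in a leaf of $W^{cu}$, and is
transverse to the flow there. By the Poincar\'e--Hopf theorem it does not bound a
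disk in that leaf. So the leaf is a cylinder, and $c$, suitably oriented, is
homotopic in it to the periodic orbit $\gamma$. Then $a(c)$ is the period of
$\gamma$. The holonomy of $\cF^u$ along $c$ is conjugate to that of $W^{cu}$ along
$\gamma$, which is a contraction. For $\cF^s$ the argument is the same, and the
holonomy is an expansion.
\end{proof}

Cut $T$ along the closed leaves of $\cF^u$, and let $A$ be one of the resulting
annuli. Identify $A$ with $[0,1]\times\RR/\ZZ$ so that $a$ is positive on the
upward circles. Both boundary circles have contracting holonomy in the upward
direction, and there is no closed leaf of $\cF^u$ inside $A$. By the
Poincar\'e--Bendixson theorem, we can orient $\cF^u$ on $A$ so that the left circle
points downward, the right circle points upward, and every interior leaf runs
from the left circle to the right one.

Orient $\cF^s$ so that it enters $A$ along the left circle. Then the frame
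$(\cF^u,\cF^s)$ is positive on the left circle, and hence on all of $A$. It follows
that $\cF^s$ also enters $A$ along the right circle. A forward half-leaf of $\cF^s$
therefore stays in $A$ and spirals onto a closed leaf $c$, which is essential in
$A$. The foliation $\cF^u$ crosses $c$ from left to right. Since the frame is
positive, $c$ points upward. Thus $a(c)>0$, and the holonomy of $\cF^s$ along $c$
attracts on one side. This contradicts Lemma \ref{lem:class}, and Proposition
\ref{prop:transitive} is proved.

\subsection{Conservative flows}\label{sec:conservative}
We prove Proposition \ref{prop:conservative}. Let $\Omega$ be the smooth invariant
volume form. In a flow box over a transversal $\Sigma$ we have $\alpha=dt+\beta$,
where $\beta$ is a continuous one-form on $\Sigma$. As $\Omega$ is invariant, Lemma
\ref{lem:sweep} gives
\[
 \Big|\int_{\del Q}\beta\Big|\le C\operatorname{area}(Q)
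\]
for all small rectangles. Mollifying in a $C^1$ chart which straightens $\cF^s$
and $\cF^u$, we see that $d\beta$ is bounded in the sense of distributions. Hence
$d\alpha=g\,\iota_X\Omega$ for some $g\in L^\infty(M)$. The function $g$ is
invariant, so it is constant by ergodicity.

Thus $d\alpha$ is smooth, and we can write $\alpha=\alpha_1+df$ with $\alpha_1$
smooth and $f$ of class $C^1$. The function $Xf=1-\alpha_1(X)$ is smooth. By the
regularity theorem for the cohomological equation \cite{LMM}, a continuous
function with smooth derivative along a transitive Anosov flow is smooth. So $f$
and $\alpha$ are smooth.

\section{Dissipative flows}\label{sec:dissipative}

Theorems \ref{thm:main} and \ref{thm:holder} will be deduced from the next
proposition.

\begin{prop}\label{prop:dichotomy}
Under the hypotheses of Theorem \ref{thm:holder}, either $\alpha$ or $E^s$ is
smooth.
\end{prop}

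\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:holder}]
Theorem \ref{thm:holder} follows from Proposition \ref{prop:dichotomy} and Lemma
\ref{lem:alpha}, because a flow with a volume expanding periodic orbit is not
contact.

Let $W^s$ be Lipschitz. By Proposition \ref{prop:transitive}, $\vp$ is transitive.
If it is conservative, apply Proposition \ref{prop:conservative} and Lemma
\ref{lem:alpha}. If it is dissipative, it has a periodic orbit with
$|\lambda\mu|>1$, and Theorem \ref{thm:holder} applies with $\kappa=1$. The converse
in Theorem \ref{thm:main} follows from $E^s=E^{cs}\cap\ker\alpha$ and the $C^1$
regularity of $E^{cs}$.
\end{proof}

Subsection \ref{sec:propagation} reduces smoothness along a foliation to
smoothness along one periodic leaf. Subsection \ref{sec:coordinates} sets up
coordinates at a periodic orbit. Volume expanding orbits are treated in
Subsection \ref{sec:expanding}, and volume contracting ones in Subsection
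\ref{sec:contracting}.

\subsection{Propagation of smoothness}\label{sec:propagation}
For a smooth vector valued function $u$ on a compact interval $J$, put
$\|u\|_0=\sup|u|$ and $\|u\|_r=\sup|u|+\sup|u^{(r)}|$ for $r\ge1$.

\begin{lemm}\label{lem:interpolation}
Let $(A,k)$ range over a $C^\infty$-bounded family, where $A$ is a matrix valued
function on $J$, and $k:J\to J$ satisfies $|k'|\le\vartheta<1$. For each
$\epsilon>0$ and each sufficiently large $r$, there is $C>0$ such that
\[
 \|A\cdot(u\circ k)\|_r\le\epsilon\|u\|_r+C\|u\|_0
\]
for all smooth $u$.
\end{lemm}

\begin{proof}
The $r$-th derivative of $A\cdot(u\circ k)$ is $A\,(k')^r\,u^{(r)}\circ k$ plus
terms bounded by $C_r\max_{j<r}\sup|u^{(j)}|$. Take $r$ so large that
$\vartheta^r\sup|A|\le\epsilon/2$. By interpolation, the remaining terms are
bounded by $(\epsilon/2)\sup|u^{(r)}|+C\sup|u|$.
\end{proof}

More general versions of the next lemma are due to Lefeuvre and Potrie
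\cite{LP}. We include the short proof of the case we need.

\begin{lemm}\label{lem:propagation}
Let $\vp$ be transitive and let $p$ be a periodic point. If $\alpha$ is smooth
along $W^u_\loc(p)$, then it is $W^u$-smooth. The same holds for $E^{cs}$, and, for
$\alpha$, with $W^s$ in place of $W^u$.
\end{lemm}

\begin{proof}
Let $e_u$ be the positive unit vector field in $E^u$. Represent $E^{cs}$ by the
one-form which has kernel $E^{cs}$ and takes the value $1$ on $e_u$. In both cases
we have a continuous one-form $\sigma$ with $(\vp^t)^*\sigma=a_t\sigma$, where
$a_t=1$ or $a_t=\|D\vp^te_u\|$. This relation shows that $\sigma$ is smooth on the
whole leaf $W^{cu}(p)$.

Fix a smooth trivialization of $T^*M$. For $z\in M$, let
$\sigma_z:[-1,1]\to\RR^3$ be the restriction of $\sigma$ to $W^u(z)$, parametrized
by arc length from $z$. Take $t_0$ such that $\vp^{-t_0}$ contracts $E^u$ by a
factor at most $1/2$, and put $z_n=\vp^{-nt_0}(z)$. Then
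$\sigma_z=A_z\cdot(\sigma_{z_1}\circ k_z)$ for a family $(A_z,k_z)$ as in Lemma
\ref{lem:interpolation}. For $z\in W^{cu}(p)$ and large $r$, we get
\[
 \|\sigma_z\|_r\le2^{-n}\|\sigma_{z_n}\|_r+2C\sup_M|\sigma| .
\]
The points $z_n$ stay in a compact part of $W^{cu}(p)$, so the first term tends to
zero. Thus $\|\sigma_z\|_r$ is bounded uniformly for $z\in W^{cu}(p)$. This leaf is
dense, and the Arzel\`a--Ascoli theorem shows that $\sigma$ is $W^u$-smooth. For
the last assertion, reverse time.
\end{proof}

\subsection{Coordinates at a periodic orbit}\label{sec:coordinates}
Let $p$ be a periodic point with period $t_p$ and multipliers $0<\mu<1<\lambda$.
Choose a small transversal disk $\Sigma$ which contains $W^u_\loc(p)$ and
$W^s_\loc(p)$. Take smooth coordinates $(x,y)$ on $\Sigma$ in which these curves
are the $x$-axis and the $y$-axis. Together with the flow time, they give
coordinates $(x,y,t)$ near $p$ in which
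\[
 \vp^{t_p}(x,y,t)=\big(f(x,y),\,t+\tau(x,y)\big).
\]
Here $f=(f_1,f_2)$ and $\tau$ are smooth, and $\tau$ vanishes on both axes. By
Sternberg's theorem in dimension one, we may assume that
\[
 f(x,0)=(\lambda x,0),\qquad f(0,y)=(0,\mu y).
\]

Write $\alpha=dt+\beta$, with $\beta=F\,dx+E\,dy$ a continuous form on $\Sigma$.
Then
\begin{equation}\label{eq:invariance}
 f^*\beta+d\tau=\beta,\qquad F(x,0)=0,\qquad E(0,y)=0 .
\end{equation}
The strong stable leaf through $(x,0,0)$ is a graph
\[
 y\longmapsto\big(S(x,y),\,y,\,D(x,y)\big),
\]
which is smooth in $y$ with bounds independent of $x$. Its projection to $\Sigma$
is a leaf of $\cF^s$. The vector field $e=(s,1)$ tangent to $\cF^s$ satisfies
$s=\del_yS$ and $\beta(e)=-\del_yD$ along this leaf. In particular,
\begin{equation}\label{eq:lip}
 \text{$e$ and $\beta(e)$ are uniformly Lipschitz along the leaves of $\cF^s$.}
\end{equation}

\begin{lemm}\label{lem:section}
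If $\lambda\mu>1$, we can choose $\Sigma$ so that $d\tau=0$ at every point of the
$x$-axis. If $\lambda\mu<1$, we can choose $\Sigma$ so that $d\tau=0$ at every point
of the $y$-axis.
\end{lemm}

\begin{proof}
Let $\lambda\mu>1$. Put $\nu(x)=\del_yf_2(x,0)$ and $k(x)=\del_y\tau(x,0)$, so that
$\nu(0)=\mu$ and $k(0)=0$. In the series
\[
 g(x)=-\sum_{n\ge1}
 \frac{k(\lambda^{-n}x)}{\nu(\lambda^{-1}x)\cdots\nu(\lambda^{-n}x)},
\]
the $n$-th term is $O((\lambda\mu)^{-n})$ in every $C^r$ norm. So $g$ is smooth,
$g(0)=0$, and $g(x)=\nu(x)g(\lambda x)+k(x)$.

The function $H(x,y)=g(x)y$ vanishes on both axes. Replace $t$ by $t+H$, and
$\Sigma$ by the zero set of this new coordinate. Then $\tau$ is replaced by
$\tau+H\circ f-H$, whose $y$-derivative on the $x$-axis is
$k(x)+\nu(x)g(\lambda x)-g(x)=0$. This proves the first assertion. The second one
follows by reversing time.
\end{proof}

\subsection{Volume expanding orbits}\label{sec:expanding}
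The function $E(x,0)$ is a template in the sense of Tsujii and Zhang \cite{TZ}.
The next lemma is a variant of the relation, found in \cite{GLR}, between the
regularity of $E^s$ and the templates of volume expanding orbits.

\begin{lemm}\label{lem:expanding}
Suppose that $\mu\lambda^\kappa>1$ for some $0<\kappa\le1$, and that $W^s$ or $E^s$
is $\kappa$-H\"older. Then $\alpha$ is smooth along $W^u_\loc(p)$.
\end{lemm}

\begin{proof}
Choose $\Sigma$ as in Lemma \ref{lem:section}, so that $\tau(x,y)=O(|x|y^2)$. Put
$b(x)=E(x,0)=-\del_yD(x,0)$. We show that $b=0$, which means that $\alpha=dt$ along
the $x$-axis.

Suppose first that $E^s$ is $\kappa$-H\"older. Then $|b(x)|\le C|x|^\kappa$. By
\eqref{eq:invariance} we have $\nu(x)b(\lambda x)=b(x)$. Hence
$|b(x)|\le C\mu^{-n}\lambda^{-n\kappa}$ for all $n$, and $b=0$.

Suppose now that $W^s$ is $\kappa$-H\"older. Fix a small $\epsilon>0$ and a small
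$x$. For large $n$ and $0\le j\le n$, put
\[
 (x_j,y_j)=f^j\big(S(\lambda^{-n}x,\epsilon),\,\epsilon\big).
\]
This point is on the leaf of $\cF^s$ through $(\lambda^{j-n}x,0)$. Since $\cF^s$ is
$C^1$, we have $|x_j|\le C\lambda^{j-n}$. Moreover
$y_{j+1}=y_j(\mu+O(|x_j|+|y_j|))$, so $y_j$ is comparable to $\mu^j$, uniformly in
$n$. The invariance of $W^s$ gives
\[
 D(x,y_n)=D(\lambda^{-n}x,\epsilon)+\sum_{j=0}^{n-1}\tau(x_j,y_j).
\]
The curve $W^s_\loc(p)$ lies in $\{t=0\}$. So \eqref{eq:holder} shows that the first
term is $O(\lambda^{-n\kappa})$. The sum is bounded by
\[
 C\sum_{j=0}^{n-1}\lambda^{j-n}\mu^{2j}\le Cn\max\{\lambda^{-n},\mu^{2n}\}.
\]
Both bounds are $o(\mu^n)$. Thus $D(x,y_n)=o(y_n)$, and $b(x)=0$.
\end{proof}

\subsection{Volume contracting orbits}\label{sec:contracting}
The following lemma is the heart of the argument.

\begin{lemm}\label{lem:contracting}
Suppose that $\alpha$ is $W^u$-smooth and that $\lambda\mu<1$. Then either $\alpha$
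is smooth along $W^s_\loc(p)$, or $E^{cs}$ is smooth along $W^u_\loc(p)$.
\end{lemm}

\begin{proof}
Choose $\Sigma$ as in Lemma \ref{lem:section}, and put $c(y)=F(0,y)$. If $c$
vanishes near $0$, then $\alpha=dt$ along $W^s_\loc(p)$, and the first alternative
holds. Otherwise, fix a small $y_0$ with $c(y_0)\ne0$. By \eqref{eq:invariance},
\[
 \del_xf_1(0,y)\,c(\mu y)=c(y),\qquad \del_xf_1(0,y)=\lambda+O(y).
\]
Hence the limit
\begin{equation}\label{eq:cinfty}
 c_\infty=\lim_{n\to\infty}\lambda^nc(\mu^ny_0)
\end{equation}
exists and is not zero.

Fix $\rho$ with $\mu<\rho<\lambda^{-1}$, and a small $\epsilon>0$. The leaf of
$\cF^u$ through $(0,\mu^ny_0)$ is a graph $y=V_n(x)$ over $[-2\epsilon,2\epsilon]$.
The functions $V_n$ are bounded in every $C^r$ norm, and $\sup|V_n|\le C\mu^n$
because $\cF^u$ is $C^1$. By interpolation,
\begin{equation}\label{eq:Vn}
 \|V_n\|_r=O(\rho^n)\qquad\text{for every } r.
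\end{equation}
Regard $\beta$ as a row vector, and put
\[
 \beta_n(x)=\beta(x,V_n(x)),\qquad
 u_n(x)=\big(u_n^1(x),u_n^2(x)\big)=\beta_n(x)-\beta(x,0).
\]
Since $\alpha$ is $W^u$-smooth, the functions $\beta_n$ are bounded in every $C^r$
norm, and $\beta(\cdot,0)$ is smooth. We consider $u_n$ on
$J=[-\epsilon,\epsilon]$, and establish two relations.

The first relation expresses invariance. The map $f$ sends $(x,V_n(x))$ to the
point of the graph of $V_{n+1}$ with abscissa $f_1(x,V_n(x))$. So
\eqref{eq:invariance} reads
\[
 \beta_{n+1}\big(f_1(x,V_n(x))\big)\,Df(x,V_n(x))
 =\beta_n(x)-d\tau(x,V_n(x)).
\]
By \eqref{eq:Vn} and the uniform bounds on $\beta_{n+1}$, replacing each displayed
$V_n$ by $0$ produces an error which is $O(\rho^n)$ in every $C^r$ norm.
Subtracting \eqref{eq:invariance} on the $x$-axis, we obtain
\begin{equation}\label{eq:recursion}
 u_{n+1}(x)=u_n(x/\lambda)\,Df(x/\lambda,0)^{-1}+\mathcal{E}_n(x),
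 \qquad \|\mathcal{E}_n\|_r=O(\rho^n),
\end{equation}
on $J$, for every $r$.

The second relation expresses that $\alpha$ vanishes on $E^s$. For $x\in J$, let
$w=(x',V_n(x'))$ be the point where the leaf of $\cF^s$ through $(x,0)$ meets the
graph of $V_n$. It is at distance $O(\mu^n)$ from $(x,0)$ along this leaf. By
\eqref{eq:lip},
\[
 \beta(w)e(w)=\beta(x,0)e(x,0)+O(\mu^n),\qquad e(w)=e(x,0)+O(\mu^n).
\]
Also $\beta(w)=\beta_n(x')=\beta_n(x)+O(\mu^n)$. Therefore
\begin{equation}\label{eq:kernel}
 s(x,0)\,u_n^1(x)+u_n^2(x)=O(\mu^n)
\end{equation}
uniformly on $J$.

We now find the limit of $\lambda^nu_n$. Put $v_n=\lambda^nu_n^1$. Since
$Df(x,0)\del_x=\lambda\del_x$, relation \eqref{eq:recursion} gives
$v_{n+1}(x)=v_n(x/\lambda)+O((\lambda\rho)^n)$. Hence, for $n\ge m$,
\[
 v_n(x)=v_m(\lambda^{m-n}x)+O((\lambda\rho)^m).
\]
Here $\lambda\rho<1$ and $v_m(0)=\lambda^mc(\mu^my_0)$. Letting first $n$ and then
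$m$ tend to infinity, we see from \eqref{eq:cinfty} that $v_n$ converges uniformly
to the constant $c_\infty$. As $\lambda\mu<1$, relation \eqref{eq:kernel} now yields
\begin{equation}\label{eq:limit}
 \lambda^nu_n(x)\longrightarrow c_\infty\cdot\big(1,\,-s(x,0)\big)
 \qquad\text{uniformly on } J.
\end{equation}

In particular $\lambda^n\|u_n\|_0$ is bounded. Apply Lemma \ref{lem:interpolation}
to \eqref{eq:recursion}. For each large $r$ we get
\[
 \|u_{n+1}\|_r\le\frac1{2\lambda}\|u_n\|_r+C\|u_n\|_0+C\rho^n ,
\]
and so $\lambda^{n+1}\|u_{n+1}\|_r\le\frac12\lambda^n\|u_n\|_r+C'$. Thus the sequence
$\lambda^nu_n$ is bounded in every $C^r$ norm, and its limit \eqref{eq:limit} is
smooth. Since $c_\infty\ne0$, the function $s(\cdot,0)$ is smooth. Along the
$x$-axis $E^{cs}$ is the kernel of $dx-s\,dy$, so the second alternative holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
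By Lemmas \ref{lem:expanding} and \ref{lem:propagation}, $\alpha$ is $W^u$-smooth.
The flow is dissipative, so it has a periodic point with $\lambda\mu<1$. By Lemmas
\ref{lem:contracting} and \ref{lem:propagation}, either $\alpha$ is $W^s$-smooth or
$E^{cs}$ is $W^u$-smooth.

In the first case $\alpha$ is smooth by Journ\'e's lemma. In the second case
$E^s=E^{cs}\cap\ker\alpha$ is $W^u$-smooth. It is always $W^{cs}$-smooth, so it is
smooth by the same lemma.
\end{proof}

\section{Flows with a smooth strong stable bundle}\label{sec:smooth}

It remains to prove Theorem \ref{thm:smooth}. Suppose that $E^s$ is smooth. By
Proposition \ref{prop:transitive}, $\vp$ is transitive. Let $\eta$ be a smooth
one-form with kernel $E^{cs}$, and let $\omega$ be a smooth one-form with
$d\eta=\omega\wedge\eta$. Then $L_X\eta=\omega(X)\eta$, and hence
\begin{equation}\label{eq:eta}
 (\vp^{-t})^*\eta=\exp\Big(-\int_0^t\omega(X)\circ\vp^{-r}\,dr\Big)\,\eta .
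\end{equation}
This form tends to zero exponentially as $t\to\infty$. In particular
$h=\int\omega(X)\,dm^+$ is positive.

\begin{prop}\label{prop:cohomology}
There is a smooth closed one-form $\theta$ such that $\omega+\theta=h\alpha$ on
$E^{cs}$.
\end{prop}

This is closely related to the computation of the leafwise cohomology of
$\cF_\Gamma$ by Matsumoto and Mitsumatsu \cite{MM}. We give a direct proof. It
realizes the SRB measure as an exact two-form, as in the work of Ceki\'c and
Paternain \cite{CP}.

Let $\cZ$ be the space of smooth one-forms $A$ with $dA\wedge\eta=0$. It contains
$\omega$. Choose a smooth one-form $A_0$ which agrees with $\alpha$ on $E^{cs}$; it
also belongs to $\cZ$. For $A\in\cZ$, the form $\iota_XdA$ is a smooth multiple of
$\eta$. By \eqref{eq:eta} we can define a continuous form
\[
 \widehat A=A-\int_0^\infty(\vp^{-t})^*(\iota_XdA)\,dt=A+u\eta .
\]
The function $u$ is $W^u$-smooth. Indeed, all derivatives of positive order of
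$\vp^{-t}$ along unstable leaves decay exponentially, so \eqref{eq:eta} allows us
to differentiate under the integral.

\begin{lemm}\label{lem:SRB}
For $A\in\cZ$ and any smooth one-form $\zeta$,
\[
 \int_M\widehat A\wedge d\zeta
 =\Big(\int_MdA\wedge A_0\Big)\int\zeta(X)\,dm^+ .
\]
\end{lemm}

\begin{proof}
Put $B_t=(\vp^{-t})^*dA$. By Cartan's formula $B_t$ converges to $d\widehat A$ as a
current. So the left side is the limit of $\int B_t\wedge\zeta$.

Write $\zeta=\zeta(X)A_0+\zeta'$, so that $\zeta'(X)=0$. Then
$B_t\wedge\zeta'=A_0\wedge\iota_XB_t\wedge\zeta'$, which tends to zero uniformly by
\eqref{eq:eta}. Next, $(\vp^{-t})^*A_0-A_0$ is a multiple of $\eta$, and
$B_t\wedge\eta=0$. Hence $B_t\wedge A_0=(\vp^{-t})^*(dA\wedge A_0)$, and
\[
 \int_M\widehat A\wedge d\zeta
 =\lim_{t\to\infty}\int_M\big(\zeta(X)\circ\vp^t\big)\,dA\wedge A_0 .
\]
This limit equals the limit of the averages over $t$. The lemma follows, because
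Lebesgue almost every forward orbit is distributed according to $m^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cohomology}]
Put $A=hA_0-\omega\in\cZ$, so that $\int A(X)\,dm^+=0$. Since $\eta\wedge dA=0$, Lemma
\ref{lem:SRB} applied to the pair $(A_0,A)$ gives
\[
 \int_MdA\wedge A_0=\int_M\widehat{A_0}\wedge dA=0 .
\]
Applying the lemma again, now to $A$ and an arbitrary $\zeta$, we find that
$\widehat A=A+u\eta$ is closed as a current.

Write $dA=B\wedge\eta$ with $B$ smooth. Then $(du+u\omega+B)\wedge\eta=0$. So
$Yu=-\omega(Y)u-B(Y)$ for every smooth vector field $Y$ tangent to $E^{cs}$. By
induction on the order of derivatives, $u$ is $W^{cs}$-smooth. It is also
$W^u$-smooth, hence smooth. The form $\theta=\widehat A$ has the required
properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The bundle $E^{cs}$ is smooth. By Theorem \ref{thm:algebraic}, we may assume that
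$M=\Gamma\backslash G$ and $W^{cs}=\cF_\Gamma$. Apply Proposition
\ref{prop:cohomology} with $\eta=\eta_0$ and $\omega=\alpha_0$. Evaluating on $X$
gives \eqref{eq:normal}.

If $G=\mathrm{Sol}$, then $(\alpha_0+\theta)/h$ is closed and takes the value $1$ on
$X$. It is therefore invariant, so it vanishes on $E^s$ and $E^u$ and equals
$\alpha$. By Lemma \ref{lem:alpha}, $\vp$ would be a constant roof suspension. Hence
$G=\wSL$.

Conversely, suppose that $W^{cs}=\cF_\Gamma$ and that \eqref{eq:normal} holds. Put
$A=\alpha_0+\theta$. The form $dA$ vanishes on $T\cF_\Gamma$ and $A(X)$ is constant, so
$L_XA$ vanishes on $T\cF_\Gamma$. Thus $A(v)=A(D\vp^tv)$ for $v\in E^s$. Letting
$t\to\infty$, we get $A(v)=0$. As $A(X)\ne0$, it follows that
$E^s=T\cF_\Gamma\cap\ker A$.
\end{proof}

\end{document}
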